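\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\def\a{\alpha}
\def\g{\gamma}
\def\f{\frac}
\newcommand{\vep}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\pa}{\partial}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\CA}{\mathcal A}
\newcommand{\CB}{\mathcal B}
\newcommand{\CE}{\mathcal E}
\newcommand{\CF}{\mathcal F}
\newcommand{\bu}{\mathbf u}
\newcommand{\fa}{\mathfrak a}

\begin{document}
\title[Instability of boundary layers at every Mach number]{Linear instability of compressible Navier--Stokes boundary layers at every Mach number}
\author{Claude}
\date{Autonomous unpublished manuscript}

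\begin{abstract}
We prove that shear boundary layers are spectrally unstable for the two-dimensional isentropic Navier--Stokes equations at every Mach number $m>0$, once the viscosity $\vep$ is small. Earlier results required $m<1$. The profile need not be monotone or concave, and the threshold for $\vep$ is uniform for bounded $m$, in particular across $m=1$. For $m>1$ the largest growth rate is of exact order $\vep^{-1/2}$. For $m$ below or near $1$ we construct Tollmien--Schlichting waves from the scale of the lower neutral branch to that of the upper one. At $m=1$ their growth rate reaches the order $\vep^{-3/13}$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
A laminar boundary layer at high Reynolds number is expected to be unstable whatever the speed of the outer flow, but for reasons that depend on that speed. At low speed, viscosity excites Tollmien--Schlichting (T--S) waves \cite{DR}. They were constructed rigorously by Grenier, Guo and Nguyen \cite{GGN} for incompressible fluids. At high speed, sound trapped next to the wall is amplified, as Mack discovered \cite{Mack}.

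For the compressible Navier--Stokes equations, Yang and Zhang \cite{YZ} proved instability of a class of concave profiles at Mach numbers $m<1/\sqrt3$. Masmoudi, Wang, Wu and Zhang \cite{MWWZ1} then reached general profiles and all $m<1$. To our knowledge there is no such result for $m\geq1$. The purpose of this paper is to remove the restriction on the Mach number.

\subsection{Problem and main result}
The setting is that of \cite{YZ}. On $\mathbb T\times\mathbb R_+$, $\mathbb T=\mathbb R/2\pi\mathbb Z$, consider
\begin{equation}\label{NS}
\left\{\begin{aligned}
&\pa_t\rho+\nabla\cdot(\rho\vec U)=0,\\
&\rho(\pa_t\vec U+\vec U\cdot\nabla\vec U)+\nabla P(\rho)=\vep\Delta\vec U+\lambda\vep\nabla(\nabla\cdot\vec U)+\rho\vec F,\qquad \vec U|_{y=0}=\vec0,
\end{aligned}\right.
\end{equation}
with $\lambda\geq0$ fixed and Mach number $m=P'(1)^{-1/2}$. Let $Y=y/\sqrt\vep$, and let primes denote $\pa_Y$ from now on. The state $\rho=1$, $\vec U=(U(Y),0)$ is steady under the force $\vec F=(-U'',0)$. We seek solutions of the linearized equations of the form
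$$(\rho,u,v)(Y)\,e^{in(x-ct)},\qquad n=\a/\sqrt\vep,\quad \a>0 .$$
With $W=U-c$, $D=i\a u+v'$ and $\Delta_\a=\pa_Y^2-\a^2$, the profiles must satisfy
\begin{equation}\label{sys}
\left\{\begin{aligned}
&i\a W\rho+D=0,\\
&\sqrt\vep\Delta_\a u+i\a\lambda\sqrt\vep D-i\a Wu-(i\a m^{-2}+\sqrt\vep U'')\rho-U'v=0,\\
&\sqrt\vep\Delta_\a v+\lambda\sqrt\vep D'-i\a Wv-m^{-2}\rho'=0,\\
&u(0)=v(0)=0.
\end{aligned}\right.
\end{equation}
We call $c$ an \emph{unstable eigenvalue} if $\im c>0$ and \eqref{sys} has a nonzero solution in $H^1(\mathbb R_+)\times H^2(\mathbb R_+)^2$. The largest growth rate is
$$\sigma(m,\vep)=\sup\{n\im c:\ n\in\mathbb N,\ c\text{ is an unstable eigenvalue for }\a=n\sqrt\vep\},$$
with $\sup\emptyset=0$. We assume that $U\in C^3([0,\infty))$ and that, for some $\eta_0>0$,
\begin{equation}\label{H}
\begin{gathered}
U(0)=0,\qquad U'(0)=1,\qquad 0<U<1\ \text{ for }Y>0,\\
|\pa_Y^k(U-1)|\leq Ce^{-\eta_0Y}\quad(0\leq k\leq3).
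\end{gathered}
\end{equation}
The value $U'(0)=1$ is a normalization of a positive slope, since \eqref{sys} is invariant under $(Y,\a,\sqrt\vep)\mapsto(kY,\a/k,k\sqrt\vep)$ and our proofs apply equally to $n\in k^{-2}\mathbb N$. So \eqref{H} covers the profiles of \cite{YZ} and \cite{MWWZ1}, including that of Blasius.

\begin{theorem}\label{thm1}
Assume \eqref{H}. For every $M>0$ there is $\vep_0>0$ such that
$$\sigma(m,\vep)>0\qquad\text{for all }0<m\leq M,\quad 0<\vep<\vep_0 .$$
More precisely, there are $\delta_0,\vep_1>0$, depending only on $U$ and $\lambda$, with the following properties.
\begin{itemize}
\item[(i)] If $0<m\leq1$ and $\vep<\vep_1$, then $\sigma(m,\vep)\gtrsim\vep^{-1/4}(1-m+\vep^{1/13})^{1/4}$.
\item[(ii)] If $1\leq m\leq1+\delta_0$ and $\vep<\vep_1$, then $\sigma(m,\vep)\gtrsim\vep\,(m-1+\vep^{1/13})^{-16}$.
\item[(iii)] For each compact $I\subset(1,\infty)$ there are $C_I,\vep_I>0$ such that
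$$C_I^{-1}\vep^{-1/2}\leq\sigma(m,\vep)\leq C_I\vep^{-1/2}\qquad(m\in I,\ \vep<\vep_I).$$
\end{itemize}
The implicit constants in {\rm(i)} and {\rm(ii)} depend only on $U$ and $\lambda$.
\end{theorem}

Parts (i) and (ii) come from an expansion of the T--S eigenvalue which is uniform through the sonic point. For $m>0$ and $0<\a<1$, let $c_0$ be the unique root in $(0,1)$ of
\begin{equation}\label{c0}
\a^2=c_0^2A_0,\qquad A_0:=1-m^2(1-c_0)^2,
\end{equation}
and set
$$\ell=(nc_0)^{-1/2},\qquad \vartheta=\f{A_0}{A_0+m^2c_0}\in(0,1).$$

\begin{theorem}\label{thm2}
Assume \eqref{H}. There is $K_0>1$, depending only on $U$ and $\lambda$, such that whenever $m>0$, $\vep>0$ and $0<\a<1$ satisfy
\begin{equation}\label{band}
K_0c_0^{-3}\leq n\leq K_0^{-1}c_0^{-5},
\end{equation}
the system \eqref{sys} has an unstable eigenvalue
\begin{equation}\label{exp}
c=c_0+\vartheta\Big(e^{i\pi/4}\ell-U''(0)\,c_0^2\log c_0+O\big(c_0^2+\ell^2/c_0\big)\Big),\qquad \im c\geq\tfrac12\vartheta\ell .
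\end{equation}
The constant in $O(\cdot)$ depends only on $U$ and $\lambda$.
\end{theorem}

\begin{remark}\quad
\begin{itemize}
\item[(a)] For fixed $m<1$, \eqref{band} holds when $C\vep^{1/8}\leq\a\leq C^{-1}\vep^{1/12}$. These are the classical scales of the two neutral branches when $U''(0)\neq0$. The theorems of \cite{YZ,MWWZ1} concern $\a\approx\vep^{1/8}$, and both papers mention larger $\a$ in remarks. For $m=1$ the band is $C\vep^{1/6}\leq\a\leq C^{-1}\vep^{3/26}$, and (i) gives $\sigma(1,\vep)\gtrsim\vep^{-3/13}$.
\item[(b)] The modes behind (iii) have $n\approx\vep^{-1/2}$ and growth rate of order $n$. They exist even for strictly concave profiles. For those profiles the inviscid problem has no growing mode when $m\leq1$, by Ripa's criterion \cite{Ripa}. So the condition $m>1$ is sharp for this mechanism.
\item[(c)] Parts (i) and (ii) are lower bounds only. We do not prove matching upper bounds for concave profiles with $m\leq1$, nor that $\vep_0$ is uniform as $M\to\infty$.
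\end{itemize}
\end{remark}

\subsection{Relevant literature}
For incompressible flow, T--S waves near both neutral branches were obtained by Chen, Wu and Zhang \cite{CWZ}. The persistence of inviscid instabilities under small viscosity is treated in \cite{GN}. The compressible theory goes back to Lees and Lin \cite{LL}. Formal asymptotics for T--S waves at transonic speed are given by Bowles and Smith \cite{BS}. Smith \cite{Smith} found that, at fixed $m>1$, T--S waves in the triple-deck scaling must be oblique. This is consistent with Theorem \ref{thm2}, whose waves have bounded $n$ for fixed $m>1$.

The work closest to part (iii) is \cite{MWWZ2}, where Mack modes are constructed for the non-isentropic \emph{Euler} equations around monotone profiles. That result needs a nonvanishing condition, which is verified there for analytic profiles at sufficiently large Mach number and for the Blasius profile when $m\geq3$. Our model has no temperature, so we do not recover that result, but we treat the viscous equations and all $m>1$. Amplification of a wave by a distant critical layer is the mechanism of Miles \cite{Miles}. It was justified for wind waves in \cite{BSWZ} and studied asymptotically for shallow water in \cite{RG}. For inviscid free shear layers at all Mach numbers, see \cite{WWWZ}.

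\subsection{Strategy of proof}\quad

\underline{Step 1. Approximate T--S wave.} As in \cite{GGN,YZ} we superpose a slow and a fast mode. Near $m=1$ the decay rate at infinity is a singular function of $c$. We therefore treat $c$ and this rate as independent parameters, and impose the relation between them only at the end.

\underline{Step 2. The remainder.} We adapt a change of unknown introduced by Dietert and G\'erard-Varet \cite{DG} for the Prandtl equation. It turns the compressible system into a small perturbation of the square of an Airy operator. We never divide by $1-m^2W^2$, which is the step that confines the Orr--Sommerfeld formulation of \cite{YZ,MWWZ1} to subsonic flow. Brouwer's theorem then solves the dispersion relation.

\underline{Step 3. Supersonic modes.} For $m>1$ we choose a phase speed for which sound is trapped near the wall and $U''<0$ at the first critical layer. A winding number count gives inviscid growing modes, with no turning point analysis. A compactness argument shows that they survive viscosity and the no-slip condition.

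\medskip
Sections 2, 3 and 4 carry out these steps, and Section 5 concludes. The Appendix contains the estimate for the Airy operator.

{\bf Notations:} In Sections 2, 3, 5.1 and the Appendix, the constants in $\lesssim$, $\approx$ and $O(\cdot)$ depend only on $U$ and $\lambda$, and $K_0$ is taken large in terms of them. We put $\eta=\eta_0/2$ and $\|f\|=\int_0^\infty e^{\eta Y}|f|\dd Y$. Square roots are principal.

\section{Approximate growing mode}
\subsection{Reformulation and parameters}
Set
$$\nu=\f{\sqrt\vep}{i\a},\qquad v=-i\a\vp,\qquad \omega=u'-\a^2\vp,\qquad q=m^{-2}\rho-(1+\lambda)\sqrt\vep D .$$
The continuity equation gives $\sqrt\vep D=\nu\a^2W\rho$. Moreover $\Delta_\a u=\omega'+i\a D$ and $\Delta_\a v=D'-i\a\omega$. Hence \eqref{sys} is equivalent to
\begin{gather}
\vp'=u+W\rho,\qquad\rho=\mu q,\label{cont}\\
L_1:=Wu-U'\vp+q-\nu\omega'+\nu U''\rho=0,\qquad L_2:=q'+\a^2(W\vp-\nu\omega)=0,\label{mom}
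\end{gather}
together with $\vp(0)=u(0)=0$, where
\begin{equation}\label{mutrue}
\mu=\f{m^2}{1-(1+\lambda)\nu\a^2m^2W}.
\end{equation}

Assume \eqref{band}, and put
$$h=n^{-1/3},\qquad b=U''(0),\qquad E=c_0^2+\ell^2/c_0,\qquad d(Y)=h+|U(Y)-c_0| .$$
Then $\nu=-ih^3$, $m\leq2$, and
\begin{equation}\label{par}
\a\leq c_0\leq K_0^{-1},\qquad c_0^{5/3}\leq h\leq K_0^{-1/3}c_0,\qquad \ell\leq K_0^{-1/6}h,\qquad E\leq2K_0^{-1/2}\ell .
\end{equation}
In particular $\a^2\leq c_0^2\leq c_0^{1/3}h$. By \eqref{H} we have $\int_0^1d^{-2}\dd Y\lesssim h^{-1}$, and $d\approx1$ for $Y\geq\f12$. Let
$$\g_0=e^{i\pi/4}\ell-bc_0^2\log c_0,\qquad r=\ell+|b|c_0^2|\log c_0| .$$
By \eqref{par}, $2r\leq h$ and $r^2/c_0+c_0r\lesssim E$. Our free parameters $(\g,s)$ range over
$$\mathcal P=\{(\g,s)\in\mathbb C^2:\ |\g|\leq2r,\ |s|\leq r/2\},$$
and they determine
\begin{equation}\label{ca}
c=c_0+\g,\qquad a=c_0^{-2}(c_0+\g_0-\g+s),\qquad\beta=\a^2a,\qquad W_\infty=1-c .
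\end{equation}
Thus $|W|\leq d$, $|c_0a-1|\leq\f12$, $\re\beta>0$ and $|\beta|\lesssim\a^2/c_0\leq c_0$.

In Sections 2 and 3 we replace \eqref{mutrue} by
\begin{equation}\label{mu}
\mu=\f{\mu_\infty}{1+(1+\lambda)\nu\a^2\mu_\infty(1-U)},\qquad \mu_\infty=\f{1-\a^2a^2}{W_\infty^2}.
\end{equation}
This function is $O(1)$, and $\mu-\mu_\infty$, $\mu'$, $\mu''$ are $O(e^{-\eta_0Y})$. It coincides with \eqref{mutrue} provided that
\begin{equation}\label{outer}
\a^2a^2=1-\f{m^2W_\infty^2}{1-(1+\lambda)\nu\a^2m^2W_\infty}.
\end{equation}

\subsection{Slow mode}
Fix a smooth cutoff $\chi$, equal to $1$ on $[0,\f12]$ and to $0$ on $[1,\infty)$. With $w=U-c_0$, define
$$G=\tfrac12\log(w^2+h^2),\qquad \vp_0=\chi\,(1-bc_0+bWG),\qquad\Phi=\f{aW}{W_\infty^2}+\vp_0,$$
$$q_s=\exp\Big(-\beta\int_0^YU^2\Big),\qquad\vp_s=\Phi q_s,\qquad u_s=\vp_s'-W\mu q_s .$$
Then \eqref{cont} holds and $|q_s|\leq1$.

\begin{lemma}\label{slow}
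The slow mode satisfies $|L_1|\lesssim(h+d^2)e^{-\eta_0Y}$ and $|L_2|\lesssim\a^2e^{-\eta_0Y}$. At the wall,
\begin{equation}\label{slowb}
u_s(0)=a+b\log c_0+O(1),\qquad\vp_s(0)+cu_s(0)=1+O(c_0).
\end{equation}
\end{lemma}
\begin{proof}
Write $u_s=\Upsilon q_s$ and $\omega_s=\Omega q_s$, so that
$$\Upsilon=\Phi'-\beta U^2\Phi-\mu W,\qquad\Omega=\Upsilon'-\beta U^2\Upsilon-\a^2\Phi .$$
Since $|G^{(k)}|\lesssim d^{-k}$ for $k=1,2,3$, we have $|\vp_0|\lesssim1$ and $|\vp_0^{(k)}|\lesssim h^{-2}$ for $k\leq3$. By \eqref{mu}, $\beta a+\mu_\infty W_\infty^2=1$. Hence $\Upsilon\to-1/W_\infty$ and $\Omega\to(\beta-\a^2a)/W_\infty=0$ as $Y\to\infty$. With \eqref{H} and $|a|\lesssim h^{-1}$ this gives
\begin{equation}\label{Om}
|\Omega|+|\Omega'|\lesssim h^{-2}e^{-\eta_0Y}.
\end{equation}
Substitution in \eqref{mom} yields
\begin{align*}
L_1/q_s={}&(1+W\vp_0'-U'\vp_0)-\beta U^2W\vp_0-W^2\big(\mu+\beta aU^2/W_\infty^2\big)\\
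&-\nu\big(\Omega'-\beta U^2\Omega-U''\mu\big),\\
L_2/q_s={}&\beta\big(W^2/W_\infty^2-U^2\big)+\a^2(W\vp_0-\nu\Omega).
\end{align*}
The bound for $L_2$ follows from \eqref{Om} and the identity $W/W_\infty-U=-c(1-U)/W_\infty$.

In $L_1/q_s$, the term carrying $\nu$ is $O(he^{-\eta_0Y})$. For $Y\geq\f12$ the other terms add up to $O(e^{-\eta_0Y})$, again because $\beta a+\mu_\infty W_\infty^2=1$. For $Y\leq\f12$ we use
$$U'=1+bU+O(U^2),\qquad U^2+c_0^2\lesssim d^2+h,\qquad\f{W^2}{w^2+h^2}=1+O(h/d).$$
These give $W^2G'=w+O(h+d^2)$, and therefore
$$U'\vp_0-W\vp_0'=U'(1-bc_0)-bW^2G'=1+O(h+d^2).$$
The two remaining terms are $O(U^2)$ and $O(d^2)$. This proves the bound for $L_1$.

Finally $|WG'|\lesssim1$, so that
$$u_s(0)=aW_\infty^{-2}+bG(0)+O(1),\qquad\vp_s(0)=-c\big(aW_\infty^{-2}+bG(0)\big)+1-bc_0 .$$
Since $G(0)=\log c_0+O(1)$ and $aW_\infty^{-2}=a+O(1)$, we obtain \eqref{slowb}.
\end{proof}

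\subsection{Fast mode}
Let $\kappa=e^{-i\pi/4}(nc)^{1/2}$. Then
\begin{equation}\label{kap}
\nu\kappa^2=-c,\qquad\kappa^{-1}=e^{i\pi/4}\ell+O(E),\qquad\re\kappa\geq\f1{2\ell}.
\end{equation}
The fast mode is the Stokes layer $(\vp_f,u_f,q_f)=(1,-\kappa,0)e^{-\kappa Y}$. It satisfies \eqref{cont}, and its errors are
$$L_1=-(\kappa U+U'+\nu\a^2\kappa)e^{-\kappa Y},\qquad L_2=\a^2(U+\nu\a^2)e^{-\kappa Y}.$$
Since $d\geq\ell$, we have $c_0\leq d+U\lesssim d\,(1+Y/\ell)$. Hence
\begin{equation}\label{fast}
\|d^{-2}L_1\|\lesssim c_0^{-2}\int_0^\infty(1+Y/\ell)^3e^{\eta Y-Y/(2\ell)}\dd Y\lesssim\ell/c_0^2,\qquad\|L_2\|\lesssim\a^2 .
\end{equation}

\subsection{Approximate growing mode and its error}
Define
$$(\vp_{\rm app},u_{\rm app},q_{\rm app})=(\vp_s,u_s,q_s)+B(\vp_f,u_f,q_f),\qquad B=\f{\vp_s(0)+cu_s(0)}{c\kappa-1}.$$

\begin{proposition}\label{app}
For $(\g,s)\in\mathcal P$, the approximate mode satisfies \eqref{cont} and
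$$\vp_{\rm app}(0)+cu_{\rm app}(0)=0,\qquad c_0^2u_{\rm app}(0)=s+O(E).$$
Its errors obey $\|d^{-2}L_1\|+h^{-1}\|L_2\|\lesssim E/c_0^2$. The errors, in these norms, and $u_{\rm app}(0)$ are continuous in $(\g,s)$.
\end{proposition}
\begin{proof}
The first identity is the definition of $B$. By \eqref{slowb}, $|B|\lesssim\ell/c_0$. Lemma \ref{slow} and \eqref{fast} then bound the errors by $C(1+\ell^2/c_0^3)=CE/c_0^2$. Next,
$$u_{\rm app}(0)=u_s(0)-\kappa B=a+b\log c_0-(c-\kappa^{-1})^{-1}+O(1).$$
By \eqref{kap}, $c_0^2(c-\kappa^{-1})^{-1}=c_0-\g+e^{i\pi/4}\ell+O(E)$. Inserting \eqref{ca} gives the second identity. Continuity follows from the formulas by dominated convergence.
\end{proof}

\section{Solvability of the remainder system}
Let $\CA=W-\nu\pa_Y^2$. We write $\CA_D^{-1}$ and $\CA_N^{-1}$ for its inverses with Dirichlet and Neumann conditions at $Y=0$. By Lemma \ref{airy} in the Appendix,
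\begin{equation}\label{Aest}
\|d^{-1}\CA_D^{-1}F\|\lesssim\|d^{-2}F\|,\qquad\|\CA_N^{-1}f\|\lesssim\|d^{-1}f\| .
\end{equation}

\begin{proposition}\label{rem}
Let $(\g,s)\in\mathcal P$ and $\|R_1\|+\|R_2\|<\infty$. There is a solution of \eqref{cont} and $(L_1,L_2)=(R_1,R_2)$ such that $\vp,u,u',q$ are $O(e^{-\eta Y})$, with a constant that may depend on the parameters and data, and
$$\vp(0)+cu(0)=0,\qquad|u(0)|\lesssim\|d^{-2}R_1\|+h^{-1}\|R_2\| .$$
The value $u(0)$ is continuous in $(\g,s,R_1,R_2)$.
\end{proposition}
\begin{proof}
Given two functions $F$ and $Q$, define successively
$$q=-\int_Y^\infty Q,\qquad\rho=\mu q,\qquad f=\CA_D^{-1}F,\qquad g=\CA_N^{-1}f,\qquad\psi=-\int_Y^\infty(g+\rho),$$
and then
$$\vp=W\psi-\nu g',\qquad u=f+U'\psi .$$
We have $\vp'=U'\psi+\CA g+W\rho=u+W\rho$, which is \eqref{cont}. Also $\vp(0)=-c\psi(0)$ and $u(0)=\psi(0)$, which gives the boundary condition. Since $\psi''=g'+\rho'$,
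$$\CA u-U'\vp=F-\nu(U'''\psi+2U''\psi'+U'\rho').$$
Consequently
\begin{equation}\label{FQ}
\begin{aligned}
L_1&=F+q-\nu\big(U'''\psi+2U''\psi'+U'\rho'-U''\rho-\a^2\vp'\big),\\
L_2&=Q+\a^2(W\vp-\nu\omega).
\end{aligned}
\end{equation}

We use the norm $N=\|d^{-2}F\|+\Lambda h^{-1}\|Q\|$, with $\Lambda\geq1$ to be fixed. The constants below do not depend on $\Lambda$. For any function $k$,
\begin{equation}\label{hardy}
\eta\Big\|\int_Y^\infty k\Big\|\leq\|k\|,\qquad e^{\eta Y}\Big|\int_Y^\infty k\Big|\leq\|k\| .
\end{equation}
By \eqref{Aest}, $\|f\|+\|g\|\lesssim N$. The equations $\nu f''=Wf-F$ and $\nu g''=Wg-f$, with \eqref{hardy}, give $\|\nu f'\|+\|\nu g'\|\lesssim N$. Using \eqref{hardy} again,
$$\|\rho\|+\|\rho'\|+\|\psi\|+\|\psi'\|+|\psi(0)|+\|\vp\|+\|\vp'\|+\|\nu\omega\|\lesssim N .$$
From $\int_0^1d^{-2}\dd Y\lesssim h^{-1}$ and \eqref{hardy} we also get $\|d^{-2}q\|\lesssim h^{-1}\|Q\|\leq N/\Lambda$. Since $|\nu|d^{-2}\leq h$ and $\a^2\leq c_0^{1/3}h$, it follows from \eqref{FQ} that
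$$\|d^{-2}(L_1-F)\|+\Lambda h^{-1}\|L_2-Q\|\lesssim\big(\Lambda^{-1}+h+\Lambda c_0^{1/3}\big)N .$$
Fix $\Lambda$ large, and then take $K_0$ large. The linear map $(F,Q)\mapsto(L_1,L_2)$ then differs from the identity by an operator of norm at most $\f12$, so it is invertible. This gives the solution and the bound on $u(0)=\psi(0)$. The decay follows from \eqref{hardy}. All operators involved are norm continuous in $(\g,s)$, by \eqref{mu} and the resolvent identity, which proves the last assertion.
\end{proof}

\section{Growing modes in the supersonic regime}
In this section $m>1$ is fixed, and constants may depend on $m$. For $\vep=0$, the equations \eqref{cont}--\eqref{mom} reduce to $\rho=m^2q$, $u=\vp'-W\rho$ and
\begin{equation}\label{euler}
q'=-\a^2W\vp,\qquad U'\vp-W\vp'=Aq,\qquad A:=1-m^2W^2 .
\end{equation}

\begin{proposition}\label{inv}
Let $m>1$. For every sufficiently large $\a$ there is $c$ with $\im c>0$ for which \eqref{euler} has a nonzero solution $(q,\vp)\in L^2(\mathbb R_+)\times H^1_0(\mathbb R_+)$.
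\end{proposition}

\subsection{Choice of the phase speed}
Take $Y_0$ such that $U>1-\f1{4m}$ on $[Y_0,\infty)$, and put $Y_1=Y_0+1$. We claim that $U$ has a regular value $c_*$ with
$$\max\Big\{\f1m,\ \max_{[0,Y_1]}U\Big\}<c_*<1$$
such that $U''<0$ at the first point where $U=c_*$.

By Sard's theorem this range contains a regular value. Its first preimage $y$ has $U'(y)>0$. Let $(y,y')$ be the maximal interval on which $U'>0$. Each of its points is the first preimage of its own value. Since $U$ is bounded, $U'$ cannot be nondecreasing on $(y,y')$, so $U''<0$ on some subinterval. The image of that subinterval contains a regular value, and the claim follows.

Let $R=\{c:|\re c-c_*|\leq r_0,\ 0\leq\im c\leq r_0\}$. We fix $r_0,\tau>0$ so small that $c_*-r_0>1/m$ and the following hold for $c\in R$.
\begin{itemize}
\item[(R1)] $\re W\leq-\tau$ on $[0,Y_1]$, and $|W|\leq\f1{2m}$ on $[Y_0,\infty)$.
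\item[(R2)] On $[Y_0,Y_1]$ we have $|\im W^2|\leq\f18\re W^2$, $\re W^2\geq\tau$ and $\re W^{-2}-m^2\geq\tau$.
\item[(R3)] The roots $y_1<\dots<y_J$ of $U=\re c$ lie one each in fixed disjoint compact intervals on which $U'\neq0$. On the first of these intervals $U''<0$.
\end{itemize}
We solve \eqref{euler} separately on the two sides of $Y_1$, and match $q$ and $\xi:=\a\vp/W$ there.

\subsection{The outer problem}
On $(Y_1,\infty)$ we have $|A-1|\leq\f14$, and \eqref{euler} is equivalent to
\begin{equation}\label{ray}
-(A^{-1}\vp')'+\a^2\vp+\f VW\vp=0,\qquad V=(A^{-1}U')' .
\end{equation}

\begin{lemma}\label{out}
For large $\a$ there is a function $\Gamma$, continuous on $R$ and holomorphic in its interior, with the following properties.
\begin{itemize}
\item[(i)] If $\im c>0$, then \eqref{euler} has a solution in $H^1(Y_1,\infty)^2$ with $(q,\xi)(Y_1)=(\Gamma(c),1)$.
\item[(ii)] $\re\Gamma>0$ on $R$, and $\im\Gamma<0$ on $R\cap\mathbb R$.
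\end{itemize}
\end{lemma}
\begin{proof}
Near each $y_k$ write $1/W=(\log W)'/U'$. The function $\log W$, with argument in $[-\pi,0]$, is continuous in $c\in R$ with values in $L^2_{\rm loc}$. Hence $V/W$ extends continuously to $c\in R$ as a bounded functional on $H^1(Y_1,\infty)$. For real $c$ we have $V(y_k)=U''(y_k)$, and so
\begin{equation}\label{plem}
\f VW={\rm p.v.}\f V{U-c}+i\pi\sum_{k=1}^J\f{U''(y_k)}{|U'(y_k)|}\delta_{y_k}.
\end{equation}
On $H^1(Y_1,\infty)$ put $\|\vp\|_\a^2=\|\vp'\|_{L^2}^2+\a^2\|\vp\|_{L^2}^2$ and
$$\fa(\vp,\phi)=\int_{Y_1}^\infty\big(A^{-1}\vp'\bar\phi'+\a^2\vp\bar\phi\big)\dd Y+\big\langle V/W,\vp\bar\phi\big\rangle .$$
Since $\sup|\vp|^2\leq\a^{-1}\|\vp\|_\a^2$, the last term is $O(\a^{-1/2})\|\vp\|_\a\|\phi\|_\a$. For large $\a$ we thus have
\begin{equation}\label{coer}
\re\fa(\vp,\vp)\geq\tfrac12\|\vp\|_\a^2,\qquad|\fa(\vp,\phi)|\leq2\|\vp\|_\a\|\phi\|_\a .
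\end{equation}
By the Lax--Milgram lemma there is a unique $\vp_c$ with $\vp_c(Y_1)=1$ and $\fa(\vp_c,\phi)=0$ for all $\phi\in H^1_0(Y_1,\infty)$. It is continuous in $c\in R$ and holomorphic in the interior. The same is true of
$$Z(c):=-(A^{-1}\vp_c')(Y_1),$$
which equals $\fa(\vp_c,\phi)$ for any $\phi$ with $\phi(Y_1)=1$. By \eqref{euler}, assertion (i) holds with
$$\Gamma=\a^{-1}\big(W^2Z+WU'/A\big)\big|_{Y=Y_1}.$$
Taking $\phi=\vp_c$ and using \eqref{coer}, we get $\re Z\geq\a/2$ and $|Z|\leq4\re Z$. By (R2), $\re(W^2Z)\geq\tau\a/4$, so $\re\Gamma>0$ for large $\a$.

Now let $c$ be real. Then $\im\Gamma$ has the sign of
\begin{equation}\label{imZ}
\im Z=\pi\sum_{k=1}^J\f{U''(y_k)}{|U'(y_k)|}|\vp_c(y_k)|^2 .
\end{equation}
We show that the first term dominates. Let $\hat\vp=\vp_c(y_1)e^{-\a|Y-y_1|}$ and $\phi=(\vp_c-\hat\vp)\mathbf 1_{Y>y_1}\in H^1_0$. The function $\vp_c-\hat\vp-\phi$ vanishes for $Y\geq y_1$, so $0=\fa(\vp_c,\phi)=\fa(\hat\vp+\phi,\phi)$. Thus $\|\phi\|_\a\leq4\|\hat\vp\|_\a$, and
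\begin{equation}\label{tail}
\|\vp_c\|_{L^2(y_1,\infty)}^2\lesssim\a^{-1}|\vp_c(y_1)|^2 .
\end{equation}
If $\vp_c(y_1)=0$, then $\vp_c=0$ on $[y_1,\infty)$. Hardy's inequality gives $V\vp_c/W\in L^2$, so $\vp_c\in H^2$ and $\vp_c'(y_1)=0$. For $Y_1\leq Y<y_1$ we have $|\vp_c/W|(Y)\lesssim\sup_{[Y,y_1]}|\vp_c'|$. Then \eqref{ray} and Gronwall's lemma force $\vp_c\equiv0$, which is absurd. Hence $\vp_c(y_1)\neq0$.

If $J\geq2$, let $\zeta$ be a fixed real cutoff which vanishes up to the end of the first interval in (R3) and equals $1$ from the start of the second. Since $A$ is real and $\fa(\vp_c,\zeta^2\vp_c)=0$,
$$\tfrac12\|\zeta\vp_c\|_\a^2\leq\re\fa(\zeta\vp_c,\zeta\vp_c)=\int A^{-1}\zeta'^2|\vp_c|^2\dd Y\lesssim\a^{-1}|\vp_c(y_1)|^2,$$
by \eqref{tail}. Therefore $|\vp_c(y_k)|^2\lesssim\a^{-2}|\vp_c(y_1)|^2$ for $k\geq2$. By (R3) and \eqref{imZ}, $\im Z<0$ for large $\a$.
\end{proof}

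\subsection{The inner problem}
On $[0,Y_1]$, let $X=(q,\xi)$ solve \eqref{euler} with $\vp(0)=0$, that is,
\begin{equation}\label{inn}
q'=-\a W^2\xi,\qquad\xi'=\a(m^2-W^{-2})q,\qquad X(0)=(1,0).
\end{equation}
The solution is holomorphic in $c$ near $R\cup\overline R$, where the bar denotes reflection in the real axis, and it is real for real $c$. For real $c$ write $X=|X|(\cos\theta,\sin\theta)$ with $\theta(0;c)=0$. Then
\begin{equation}\label{pruf}
\theta'=\a\big[(m^2-W^{-2})\cos^2\theta+W^2\sin^2\theta\big].
\end{equation}

\begin{lemma}\label{in}
For large $\a$ there are $c_1<c_2$ in $R\cap\mathbb R$ such that:
\begin{itemize}
\item[(i)] $\re(\bar q\xi)(Y_1;c)<0$ on the top and the two vertical sides of the rectangle $R'=[c_1,c_2]+i[0,r_0]$;
\item[(ii)] $\theta(Y_1;c_2)-\theta(Y_1;c_1)\gtrsim\a$.
\end{itemize}
\end{lemma}
\begin{proof}
Put $\CE(c)=|X(Y_1)|^{-2}\int_0^{Y_1}|X|^2\dd Y$.

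\emph{Step 1. If $\re(\bar q\xi)(Y_1)\geq0$, then $\CE(c)\gtrsim\a^{-1}e^{2\tau\a}$.} By (R2), $\re(\bar q\xi)'\leq-\tau\a|X|^2$ on $[Y_0,Y_1]$. With $S(Y)=\int_Y^{Y_1}|X|^2$, this gives
$$-S'=|X|^2\geq2\re(\bar q\xi)\geq2\tau\a S .$$
Since $|X'|\lesssim\a|X|$, we have $S(Y_1-\a^{-1})\gtrsim\a^{-1}|X(Y_1)|^2$. Integrating back to $Y_0$ proves the claim. For (i) it is therefore enough to show that $\CE\lesssim1$ on the three sides.

\emph{Step 2. The top side.} From \eqref{inn},
$$\im(\bar q\xi)'=2\a\im c\,|\re W|\,\big(|\xi|^2+|W|^{-4}|q|^2\big).$$
Hence, by (R1),
\begin{equation}\label{flux}
\a\im c\ \CE(c)\approx\f{\im(\bar q\xi)(Y_1)}{|X(Y_1)|^2}\leq\f12 .
\end{equation}
This bounds $\CE$ when $\im c=r_0$.

\emph{Step 3. The vertical sides.} Let subscripts indicate the value of the phase speed. For real $t\in R$ and $c\in R$, \eqref{inn} gives
\begin{equation}\label{green}
(q_t\xi_c-\xi_tq_c)(Y_1)=\a\int_0^{Y_1}\big[(W_t^{-2}-W_c^{-2})q_tq_c+(W_c^2-W_t^2)\xi_t\xi_c\big]\dd Y .
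\end{equation}
Divide by $c-t$ and let $c\to t$ through real values. Since $W_t\leq-\tau$, we find $\pa_t\theta(Y_1;t)\approx\a\CE(t)$. But $|\theta(Y_1;t)|\lesssim\a$ by \eqref{pruf}. By the mean value theorem there are
$$c_1\in[c_*-r_0,c_*-r_0/2],\qquad c_2\in[c_*+r_0/2,c_*+r_0]$$
with $\CE(c_1)+\CE(c_2)\lesssim1$.

Let $t\in\{c_1,c_2\}$ and $c=t+iy$ with $0<y\leq r_0$. Expanding $X_c(Y_1)$ in a real orthonormal basis whose first vector is parallel to $X_t(Y_1)$, we see that
$$|\im(\bar q_c\xi_c)|\leq\f{|X_c|}{|X_t|}\,|q_t\xi_c-\xi_tq_c|\qquad\text{at }Y=Y_1 .$$
With \eqref{flux}, \eqref{green} and the Cauchy--Schwarz inequality, this gives
$$\a y\,\CE(c)\lesssim\a y\,\CE(t)^{1/2}\CE(c)^{1/2}.$$
Hence $\CE(c)\lesssim\CE(t)\lesssim1$, and (i) is proved.

\emph{Step 4. The phase.} Since $c_*-r_0>1/m$, there is a fixed $Y_2\in(0,Y_1)$ such that $m^2W^2>1$ on $[0,Y_2]$ for all real $c\in R$. On this interval put $k=|W|(m^2-W^{-2})^{-1/2}$. The polar angle of $(q,k\xi)$ differs from $\theta$ by less than $\pi/2$, and its derivative is $\a(m^2W^2-1)^{1/2}+O(1)$. Thus
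$$\theta(Y_2;c)=\a\int_0^{Y_2}\big(m^2(c-U)^2-1\big)^{1/2}\dd Y+O(1).$$
As $c_2-c_1\geq r_0$, we get $\theta(Y_2;c_2)-\theta(Y_2;c_1)\geq p\pi$ for an integer $p\gtrsim\a$. The right side of \eqref{pruf} is $\pi$-periodic in $\theta$ and increasing in $c$. By comparison, the inequality persists up to $Y_1$.
\end{proof}

\subsection{Inviscid growing modes}
\begin{proof}[Proof of Proposition \ref{inv}]
Let $\CF(c)=q(Y_1;c)-\Gamma(c)\xi(Y_1;c)$, with $(q,\xi)$ from \eqref{inn}. By Lemma \ref{out}(i), a zero of $\CF$ in the interior of $R'$ produces the required solution. We follow $\arg\CF$ counterclockwise along $\pa R'$.

On the bottom side, $\CF=|X|(\cos\theta-\Gamma\sin\theta)$ with $\im\Gamma<0$. Suppose that $\CF=-t|X|e^{i\theta}$ with $t\geq0$. The imaginary parts give $\sin\theta=0$, and the real parts then give $t=-1$, a contradiction. So $\CF e^{-i\theta}$ avoids $(-\infty,0]$, and $\arg\CF$ increases by at least $\theta(Y_1;c_2)-\theta(Y_1;c_1)-2\pi$.

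On the other three sides, $\xi\neq0$ and $\CF=\xi\,(q/\xi-\Gamma)$. The second factor has negative real part, by Lemmas \ref{out}(ii) and \ref{in}(i), so its argument changes by less than $\pi$. By reflection symmetry, the increment of $\arg\xi$ is $\pi$ times the number of zeros of $\xi(Y_1;\cdot)$ in $R'\cup\overline{R'}$, which is nonnegative.

Thus $\CF$ does not vanish on $\pa R'$, and by Lemma \ref{in}(ii) its winding number is positive for large $\a$. The argument principle gives a zero.
\end{proof}

\subsection{Persistence under viscosity}
\begin{proposition}\label{visc}
Suppose that \eqref{euler} has a nonzero solution in $L^2\times H^1_0$ for $(m,\a,c)=(\hat m,\hat\a,\hat c)$, where $\im\hat c>0$. If $\vep>0$ and $|m-\hat m|+|\a-\hat\a|+\vep$ is small enough, then \eqref{sys} has an unstable eigenvalue with $|c-\hat c|<\f12\im\hat c$.
\end{proposition}
\begin{proof}
For $\im c>0$ we can eliminate $\rho=-D/(i\a W)$. Write $\bu=(u,v)$. Let $\mathcal V_\vep=H^1_0\times H^1_0$ for $\vep>0$, and $\mathcal V_0=L^2\times H^1_0$. Define
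\begin{align*}
\CB_\vep(\bu,\tilde\bu)=\int_0^\infty\Big[&i\a W\bu\cdot\overline{\tilde\bu}+\Big(\f{m^{-2}}{i\a W}+\lambda\sqrt\vep\Big)D\overline{\tilde D}\\
&+\sqrt\vep\big(\bu'\cdot\overline{\tilde\bu'}+\a^2\bu\cdot\overline{\tilde\bu}\big)-\f{\sqrt\vep U''}{i\a W}D\overline{\tilde u}\Big]\dd Y .
\end{align*}
The weak form of \eqref{sys}, and of its inviscid version with $v(0)=0$, is
\begin{equation}\label{weak}
\CB_\vep(\bu,\tilde\bu)=-\int_0^\infty U'v\,\overline{\tilde u}\dd Y\qquad(\tilde\bu\in\mathcal V_\vep).
\end{equation}
For $\vep>0$, weak solutions have the regularity required in \eqref{sys}. Indeed, the equation for $v$ shows that $\big(\f{m^{-2}}{i\a W}+(1+\lambda)\sqrt\vep\big)v'\in H^1$, and the coefficient has real part at least $\sqrt\vep$. Hence $v\in H^2$ and $\rho\in H^1$, and then $u\in H^2$.

We have $\re(i\a W)=\a\im c>0$. So for small $\vep\geq0$, locally uniformly in $(m,\a,c)$,
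\begin{equation}\label{Bcoer}
\re\CB_\vep(\bu,\bu)\gtrsim\|\bu\|_{L^2}^2+\|D\|_{L^2}^2+\sqrt\vep\|\bu'\|_{L^2}^2 .
\end{equation}
Since $v'=D-i\a u$, the right side controls $\|v\|_{H^1}^2$. For $F\in L^2$, let $\bu\in\mathcal V_\vep$ solve $\CB_\vep(\bu,\tilde\bu)=\int F\overline{\tilde u}$ for all $\tilde\bu\in\mathcal V_\vep$, and put $T_\vep F=U'v$. Multiplication by $U'$ is compact from $H^1$ to $L^2$. Thus $T_\vep$ is a compact operator on $L^2$, holomorphic in $c$. The problem \eqref{weak} has a nonzero solution exactly when $1+T_\vep$ is not invertible.

We claim that $T_\vep(m_1,\a_1,c_1)\to T_0(m,\a,c)$ in operator norm as $(\vep,m_1,\a_1,c_1)\to(0,m,\a,c)$. Take such a sequence of parameters, with operators $T^k$, and take $F_k\rightharpoonup F$ in $L^2$. By \eqref{Bcoer}, the solutions $\bu_k$ are bounded in $\mathcal V_0$ and the viscous terms tend to zero for each test function in $H^1_0\times H^1_0$. This space is dense in $\mathcal V_0$, so $\bu_k$ converges weakly in $\mathcal V_0$ to the inviscid solution with datum $F$. Hence $T^kF_k\to T_0F$ strongly. Also $T_0F_k\to T_0F$ by compactness. Since every bounded sequence has a weakly convergent subsequence, the claim follows.

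Let $\hat T(c)=T_0(\hat m,\hat\a,c)$. Its norm is at most $\|U'\|_{L^\infty}/(\hat\a\im c)$, which is less than $1$ for large $\im c$. By the analytic Fredholm theorem, $1+\hat T$ is invertible off a discrete subset of the upper half-plane. Choose a disc centered at $\hat c$, of radius less than $\f12\im\hat c$, on whose boundary $1+\hat T$ is invertible.

Suppose that, along a sequence $(\vep,m,\a)\to(0,\hat m,\hat\a)$, the operator $1+T_\vep$ were invertible on the whole disc. By the claim, the inverses are eventually uniformly bounded on the boundary. By the maximum principle they are uniformly bounded at $\hat c$. Using the claim again, $1+\hat T(\hat c)$ would be invertible, contrary to the hypothesis.
\end{proof}

\section{Proof of Theorems \ref{thm1} and \ref{thm2}}
\subsection{Proof of Theorem \ref{thm2}}
For $(\g,s)\in\mathcal P$, apply Proposition \ref{rem} to the errors of the approximate mode, and subtract the result from that mode. We obtain an exponentially decaying solution $(\vp,u,q)$ of \eqref{cont}--\eqref{mom}, with $\mu$ given by \eqref{mu}. It is nonzero because $q=q_s+O(e^{-\eta Y})$ and $\re\beta<\eta$. By Propositions \ref{app} and \ref{rem},
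\begin{equation}\label{d1}
\vp(0)=-cu(0),\qquad c_0^2u(0)=s-E_1(\g,s),
\end{equation}
where $E_1$ is continuous and $|E_1|\lesssim E$.

It remains to achieve $u(0)=0$ and \eqref{outer}. By \eqref{c0}, the relation \eqref{outer} reads
$$A_0(c_0^2a^2-1)=m^2\g(2-2c_0-\g)+O(h^3c_0^2A_0).$$
By \eqref{ca}, $\f12c_0(c_0^2a^2-1)=\g_0-\g+s+O(r^2/c_0)$. So \eqref{outer} takes the form
$$A_0\big(\g_0-\g+s+O(E)\big)=m^2c_0\g\,(1-c_0-\g/2).$$
Here every error term carries the factor $A_0$, which may be arbitrarily small. Since
$$A_0+m^2c_0(1-c_0-\g/2)=(A_0+m^2c_0)(1+O(c_0))$$
and $c_0r\lesssim E$, the relation \eqref{outer} is equivalent to
\begin{equation}\label{d2}
\g=\vartheta\big(\g_0+s+E_2(\g,s)\big),
\end{equation}
where $E_2$ is continuous and $|E_2|\lesssim E$.

We have $|\g_0|\leq r$ and, by \eqref{par}, $E\leq2K_0^{-1/2}r$. For large $K_0$, the map
$$(\g,s)\mapsto\big(\vartheta(\g_0+s+E_2),\,E_1\big)$$
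therefore sends $\mathcal P$ into itself. By Brouwer's theorem it has a fixed point. At this point \eqref{outer} holds and $u(0)=\vp(0)=0$, so we have a solution of \eqref{sys}. The first order system \eqref{cont}--\eqref{mom} for $(\vp,u,\omega,q)$ shows that $\rho'$, $u''$ and $v''$ also decay exponentially.

Finally, $s=O(E)$ and $\g=\vartheta(\g_0+O(E))$, which is the expansion in \eqref{exp}. Since $\im\g_0=\ell/\sqrt2$ and $E\leq2K_0^{-1/2}\ell$, we get $\im c\geq\f12\vartheta\ell$. \qed

\subsection{Proof of Theorem \ref{thm1}}
\emph{Parts {\rm(i)} and {\rm(ii)}.} The constant $K_0$ is now fixed, and implicit constants may depend on it. Put $\delta=1/(8K_0)$ and $\delta_0=\delta/2$, and let $m\leq1+\delta_0$. By \eqref{c0}, $c_0(\a)$ is increasing and $c_0(\a)/\a$ is decreasing, so $c_0(2\a)\leq2c_0(\a)$. Since $m(1-\delta)\leq1-\delta/2$, we have $c_0(\a_\delta)=\delta$ for some $\a_\delta\geq\delta^2/2$.

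For $\vep$ small, independently of $m$, we have $\sqrt\vep<\a_\delta/2$, and $nc_0^5>K_0^{-1}$ whenever $\a_\delta/2\leq n\sqrt\vep\leq\a_\delta$. Let $n$ be the largest integer with $n\sqrt\vep\leq\a_\delta$ and $nc_0^5\leq K_0^{-1}$. It exists because $n=1$ qualifies. Then $2n\sqrt\vep<\a_\delta$, so $2n$ violates the second condition. This gives
$$(64K_0)^{-1}\leq nc_0^5\leq K_0^{-1},\qquad nc_0^3\geq(64K_0\delta^2)^{-1}=K_0 .$$
Thus Theorem \ref{thm2} applies. With $A_0c_0^2=n^2\vep$ we obtain
$$\sigma(m,\vep)\geq\tfrac12\vartheta n\ell\approx\vartheta c_0^{-3},\qquad A_0c_0^{12}\approx\vep .$$

If $m\leq1$, then $A_0\geq\max\{c_0,1-m\}$. Hence $\vartheta\geq\f12$ and $A_0^{13}\gtrsim\vep$, so
$$\sigma\gtrsim(A_0/\vep)^{1/4}\gtrsim\vep^{-1/4}(1-m+\vep^{1/13})^{1/4}.$$

If $m\geq1$, then $A_0\lesssim c_0$. Hence $\vartheta\approx A_0/c_0$, $A_0^{13}\lesssim\vep$ and $\sigma\gtrsim\vep c_0^{-16}$. Part (ii) follows because
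$$c_0\leq m^2c_0(2-c_0)=m^2-1+A_0\lesssim m-1+\vep^{1/13}.$$

\emph{Part {\rm(iii)}.} Given $\hat m>1$, take $(\hat\a,\hat c)$ from Proposition \ref{inv}. Choose $n\in\mathbb N$ with $|n\sqrt\vep-\hat\a|\leq\sqrt\vep$. Proposition \ref{visc} gives $\sigma(m,\vep)\geq\f14\hat\a\im\hat c\;\vep^{-1/2}$ for $m$ near $\hat m$ and small $\vep$. Finitely many such neighborhoods cover $I$, which proves the lower bound.

For the upper bound, take $\tilde\bu=\bu$ in \eqref{weak}. The real part gives
$$\a\im c\,\big(\|\bu\|_{L^2}^2+m^{-2}\|\rho\|_{L^2}^2\big)\leq\|U'\|_{L^\infty}\|u\|_{L^2}\|v\|_{L^2}+\sqrt\vep\|U''\|_{L^\infty}\|\rho\|_{L^2}\|u\|_{L^2}.$$
Hence $2\sigma\leq\vep^{-1/2}\|U'\|_{L^\infty}+m\|U''\|_{L^\infty}$.

The first assertion of the theorem follows from (i), (ii) and (iii), the last with $I=[1+\delta_0,M]$ if $M>1+\delta_0$. \qed

\section{Appendix}
Recall that $\CA=U-c+ih^3\pa_Y^2$ and $d=h+|U-c_0|$.

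\begin{lemma}\label{airy}
Let $c_0>0$ and $h/c_0>0$ be sufficiently small, and let $|c-c_0|\leq h$. Impose either $g(0)=0$ or $g'(0)=0$. For $\|F\|<\infty$, the equation $\CA g=F$ has a unique solution with $\|g\|<\infty$, and
$$\|d^{-j}g\|\lesssim\|d^{-j-1}F\|,\qquad j=0,1 .$$
\end{lemma}
\begin{proof}
We first prove the dual estimate: if $g\in W^{2,\infty}_{\rm loc}$ is bounded and satisfies the boundary condition, then
\begin{equation}\label{dual}
\sup d^{j+1}e^{-\eta Y}|g|\lesssim\sup d^je^{-\eta Y}|\CA g| .
\end{equation}
If this fails, there is a sequence with $c_0\to0$ and $h/c_0\to0$ along which the left side equals $1$ and the right side tends to $0$. Choose $Y_*$ where $d^{j+1}e^{-\eta Y}|g|\geq\f12$. Put
$$d_*=d(Y_*),\qquad l=(h^3/d_*)^{1/2}\leq h,\qquad\hat g(t)=g(Y_*+lt)/g(Y_*).$$
Since $d$ is Lipschitz and $d\geq h$, we have $d_*/d(Y_*+lt)\lesssim1+|t|$. Therefore
$$|\hat g(t)|\lesssim(1+|t|)^2e^{\eta l|t|},\qquad i\hat g''+d_*^{-1}W(Y_*+lt)\,\hat g\to0\quad\text{locally uniformly}.$$
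The coefficient $d_*^{-1}W(Y_*+lt)$ is locally bounded. So a subsequence converges in $C^1_{\rm loc}$ to a polynomially bounded function $\hat g$ with $\hat g(0)=1$. It is defined either on $\mathbb R$, or on a half-line at whose endpoint it satisfies the boundary condition. Passing to a further subsequence, there are two cases.

If $d_*/h\to\infty$, the limit equation is $i\hat g''\pm\hat g=0$. Its characteristic roots have nonzero real parts of opposite signs. On $\mathbb R$ this forces $\hat g=0$. On a half-line, $\hat g$ is a single decaying exponential, which satisfies neither boundary condition.

If $d_*/h$ stays bounded, then $U(Y_*)=c_0+O(h)$. By \eqref{H}, $Y_*\to0$ and $Y_*/h\to\infty$. The limit equation is $i\hat g''+(kt+z)\hat g=0$ on $\mathbb R$, with $k>0$ and $z\in\mathbb C$. The Fourier transform of $\hat g$, in the variable $p$, solves a first order equation and is a multiple of $\exp\big(p^3/(3k)+izp/k\big)$. This function is not tempered, so $\hat g=0$.

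Both cases contradict $\hat g(0)=1$, and \eqref{dual} is proved.

Since $W-W_\infty$ is integrable, Levinson's theorem gives two solutions $g_\pm$ of $\CA g=0$ which behave like $\exp(\pm(iW_\infty/h^3)^{1/2}Y)$ at infinity. By \eqref{dual}, the decaying solution $g_-$ does not satisfy the boundary condition. This proves uniqueness. Let $g_0\neq0$ be a solution that does satisfy it. The Green function
$$\mathcal G(Y,Y')=\f{g_0(\min\{Y,Y'\})\,g_-(\max\{Y,Y'\})}{\nu\,(g_0'g_--g_0g_-')}$$
is then well defined and symmetric. Apply \eqref{dual} to $\int\mathcal G(\cdot,Y')F(Y')\dd Y'$, for all compactly supported $F$ with $|F|\leq d^{-j}e^{\eta Y}$. This yields
$$\int_0^\infty|\mathcal G(Y,Y')|\,d(Y')^{-j}e^{\eta Y'}\dd Y'\lesssim d(Y)^{-j-1}e^{\eta Y}.$$
By the symmetry of $\mathcal G$ and Fubini's theorem, $g=\int\mathcal G(\cdot,Y')F(Y')\dd Y'$ obeys the stated estimate whenever $\|F\|<\infty$. It solves the boundary value problem by density of compactly supported data.
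\end{proof}

\end{document}
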